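\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tGa}{\widetilde{\Gamma}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wn}{\mathrm{wn}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

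\begin{document}

\title{Uniform quasi-representations of lattices and two-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kazhdan's winding number shows that a uniformly almost multiplicative map from a group to $U(n)$ need not be close to a representation. We determine these maps for every irreducible lattice in a semisimple group of rank at least two. Up to an error which is linear in the defect and independent of $n$, they are direct sums of projective representations whose multipliers come from the ambient group. It follows that winding numbers are the only obstruction to the Ulam stability of such a lattice. Stability always holds in the absence of Hermitian factors, and in general it is equivalent to the conclusion of Deligne's theorem on central extensions. If no factor has rank one, the description is valid in all tracial von Neumann algebras.
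\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a discrete group. Following Kazhdan \cite{Kaz}, a unital map $\pi:\G\to U(n)$ is called an \emph{$\ep$-representation} if
\[
\|\pi(\gamma\gamma')-\pi(\gamma)\pi(\gamma')\|\leq\ep\qquad\text{for all }\gamma,\gamma'\in\G .
\]
The group is \emph{Ulam stable} if for every $\delta>0$ there is $\ep>0$, independent of $n$, such that each $\ep$-representation lies within uniform distance $\delta$ of a unitary representation. Kazhdan proved that amenable groups have this property and that surface groups of genus at least two do not. His obstruction is a winding number, the same one that detects Voiculescu's almost commuting unitaries \cite{Voi}, \cite{EL}. It makes sense for any group. By Hopf's formula, a class $x\in H_2(\G,\Z)$ is given by a relation $\prod_{i=1}^d[a_i,b_i]=1$ in $\G$, and for small $\ep$ one obtains an integer
\begin{equation}\label{eq:wn}
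\wn(\pi,x)=\frac{1}{2\pi i}\Tr\log\Big(\prod_{i=1}^d[\pi(a_i),\pi(b_i)]\Big).
\end{equation}
Dadarlat \cite{Dad} identified this integer with a K-theory invariant. If almost multiplicativity is required only on finite sets, he showed that it takes nonzero values for every non-torsion $x$, for a class of groups that includes the finitely generated linear groups. Uniform examples in negative curvature appear in \cite{Dad2}. Two questions arise: which winding numbers are realized by uniform quasi-representations, and are there any other obstructions? We answer both for lattices of higher rank. For the second question in the non-uniform setting, see \cite{Wil}.

Burger, Ozawa and Thom \cite{BOT} used bounded generation to prove that $SL_m(\Z)$, $m\geq 3$, and its analogues over rings of $S$-integers are Ulam stable. The closest earlier work is that of Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR}. They proved Ulam stability, with a linear estimate and for all submultiplicative norms, for lattices in a large class of higher rank groups. Their hypothesis concerns the bounded cohomology of parabolic subgroups in degrees two and three, and their method is to show that an asymptotic second cohomology group vanishes. It does not reach the groups of Hermitian type, where the second bounded cohomology is nonzero.

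Let
\[
G=\prod_{i\in I}G_i,\qquad G_i=\mathbf G_i(k_i),
\]
be a finite product, where $k_i$ is a local field and $\mathbf G_i$ is a connected, simply connected, almost $k_i$-simple, $k_i$-isotropic algebraic group. The rank of $G$ is the sum of the $k_i$-ranks. A lattice $\G<G$ is \emph{irreducible} if $G_i\G$ is dense in $G$ for every $i$. Let $r\geq0$ be the number of real factors of Hermitian type. The fundamental group of the archimedean part of $G$ is $\Z^r$ modulo torsion, and the corresponding covering is a central extension
\begin{equation}\label{eq:ext}
1\to\Z^r\to\tG\to G\to1 .
\end{equation}
We write $z_1,\dots,z_r$ for a basis of its kernel, $z^k=z_1^{k_1}\cdots z_r^{k_r}$, and $\tGa$ for the preimage of $\G$ in $\tG$. The extension is bounded \cite[\S7]{BIW}. This means that we can fix a unital Borel section $s:G\to\tG$ for which the cocycle $c:G\times G\to\Z^r$ defined by
\[
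s(g)s(h)=z^{c(g,h)}s(gh)
\]
takes finitely many values. So if $\rho$ is a unitary representation of $\tGa$ with all $\rho(z_j)$ close to $1$, then $\rho\circ s$ is an $\ep$-representation of $\G$ with $\ep$ small. Our main result says that, up to small perturbations, there are no others.

\begin{theorem}\label{thm:main}
Suppose that $G$ has rank at least two. There are constants $\ep_0,C>0$, depending only on $G$ and $s$, with the following property. If $\G<G$ is an irreducible lattice and $\pi:\G\to U(n)$ is an $\ep$-representation with $\ep\leq\ep_0$, then there is a representation $\rho:\tGa\to U(n)$ such that
\begin{equation}\label{eq:main}
\sup_{\gamma\in\G}\|\pi(\gamma)-\rho(s(\gamma))\|\leq C\ep,\qquad \|\rho(z_j)-1\|\leq C\ep\quad(1\leq j\leq r).
\end{equation}
The operator norm can be replaced, in both the hypothesis and the conclusion, by any unitarily invariant submultiplicative norm on $M_n(\C)$.

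If every factor $G_i$ has rank at least two, then the operator norm statement holds for all lattices in $G$, with $U(n)$ replaced by the unitary group of any von Neumann algebra with a faithful normal tracial state.
\end{theorem}

Thus $\pi$ is close to a direct sum of projective representations with multipliers $\exp(2\pi i\,t\cdot c)$, where the vectors $t\in\R^r$ are small. We will see that every summand with $t\neq0$ has a nonzero winding number. If $r=0$, then $\tGa=\G$, so all irreducible higher rank lattices in groups without Hermitian factors are Ulam stable.

For general $r$, Theorem~\ref{thm:stab} shows that $\G$ is Ulam stable if and only if the winding numbers of its $\ep$-representations vanish for small $\ep$. This happens exactly when a finite index subgroup of $\Z^r$ dies in every finite quotient of $\tGa$. Deligne \cite{Del} derived the latter condition from the congruence subgroup property, and so it holds for all non-uniform irreducible lattices in real groups of higher rank. We do not decide it for those cocompact lattices with $r>0$ whose congruence subgroup problem is open. Theorem~\ref{thm:main} applies to them nonetheless.

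As in \cite{GLMR}, the proof of Theorem~\ref{thm:main} induces $\pi$ to $G$ and exploits amenable subgroups and the Mautner phenomenon. These ideas go back to the linear theorem of Burger and Monod \cite{BM}. We do not linearize, however. The main point is that once the induced map has been corrected on a split torus, the trace forces its corrections on the root groups to be \emph{unique}. They therefore satisfy the Steinberg relations exactly, and they generate a central extension of $G$. This last step follows Steinberg \cite{Ste} and Deodhar \cite{Deo}. Damjanovi\'c and Katok \cite{DK} used the same relations in a similar way to prove cocycle rigidity.

Both the rank and the trace are needed. Lattices of rank one have many quasimorphisms \cite{Fuj} and hence are not Ulam stable \cite{BOT}. On infinite dimensional Hilbert spaces, stability fails for all groups with a nonabelian free subgroup \cite{BOT}, and according to the recent preprint \cite{OAI} it fails for all countable nonamenable groups.

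\section{Induction and amenable subgroups}

In this section and the next, $G$ has rank at least two, $M$ is a von Neumann algebra with a faithful normal tracial state, and we are in one of two cases:
\begin{enumerate}[(A)]
\item $\G$ is irreducible, $M=M_n(\C)$, and $\nn{\cdot}$ is a unitarily invariant submultiplicative norm;
\item every $G_i$ has rank at least two, and $\nn{\cdot}$ is the operator norm.
\end{enumerate}
In either case
\begin{equation}\label{eq:norm}
\|x\|\leq\nn{x}=\nn{x^*},\qquad \nn{axb}\leq\|a\|\,\nn{x}\,\|b\| .
\end{equation}
We fix a unital map $\pi:\G\to U(M)$ with $\nn{\pi(\gamma\gamma')-\pi(\gamma)\pi(\gamma')}\leq\ep$ for all $\gamma,\gamma'$. Since $\G$ is countable, we may assume that $M$ has separable predual. The constants implicit in $O(\ep)$ depend only on $G$ and $s$, and $\ep$ is assumed to be small in terms of these constants.

Give $X=G/\G$ its invariant probability measure and let $\MM=L^\infty(X,M)$. Integrating the trace of $M$ gives a faithful normal tracial state $\tau$ on $\MM$, with associated norm $\|x\|_2=\tau(x^*x)^{1/2}$. Let $\lambda(g)$, $g\in G$, be the canonical unitaries in the crossed product $\MM\rtimes G$. They depend strongly continuously on $g$, and $\lambda(g)x\lambda(g)^*=x(g^{-1}\,\cdot\,)$ for $x\in\MM$. Define $\nn{\lambda(g)x}$ to be the essential supremum of $\nn{x(\cdot)}$ over $X$. This norm satisfies \eqref{eq:norm} on the union of the spaces $\lambda(g)\MM$, and its closed balls in $\lambda(g)\MM$ are ultraweakly closed.

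The unitaries $\lambda(g)f$, with $f\in U(\MM)$, form a group $\UU$, and there is an exact sequence
\[
1\to U(\MM)\to\UU\stackrel{q}{\longrightarrow}G\to1 .
\]
Conjugation by an element of $\UU$ preserves $\MM$ and $\tau$. A \emph{lift} of a subgroup $L<G$ is a homomorphism $\varphi:L\to\UU$ with $q\circ\varphi=\mathrm{id}_L$. Continuity of lifts refers to the strong operator topology.

Choose a Borel set $D$ with $G=\bigsqcup_{\gamma\in\G}D\gamma$, and let $\ell:G\to\G$ take the value $\gamma$ on $D\gamma$. The map induced by $\pi$ is
\[
\Pi:G\to\UU,\qquad \Pi(g)=\lambda(g)f_g,\qquad f_g(h\G)=\pi\big(\ell(gh)\ell(h)^{-1}\big).
\]
Since $(g,h\G)\mapsto\ell(gh)\ell(h)^{-1}$ is a cocycle,
\begin{equation}\label{eq:Pi}
\nn{\Pi(gg')-\Pi(g)\Pi(g')}\leq\ep\qquad\text{for all }g,g'\in G .
\end{equation}
The function $f_g$ equals $1$ on the image of $D\cap g^{-1}D$. As $D$ has finite measure, it follows that $\Pi(g)\to1$ strongly when $g\to1$.

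\begin{lemma}[cf.\ \cite{Kaz}, \cite{BOT}]\label{lem:amen}
Let $L<G$ be amenable as a discrete group.
\begin{enumerate}[(i)]
\item If $\ep\leq1/100$, then $L$ has a lift $\varphi$ with $\nn{\varphi(g)-\Pi(g)}\leq2\ep$ for all $g\in L$.
\item If two lifts of $L$ satisfy $\sup_g\nn{\varphi_1(g)-\varphi_2(g)}\leq\delta<1$, then $\varphi_1=v\varphi_2(\cdot)v^*$ for some $v\in U(\MM)$ with $\nn{v-1}\leq3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We check that the usual averaging argument stays inside $\UU$. Let $m$ be a right invariant mean on $L$. Means of operator valued functions are taken ultraweakly.

(i) Suppose that $\varphi:L\to\UU$ is a section of $q$ with defect at most $\eta\leq1/100$, in the sense of \eqref{eq:Pi}. Put
\[
\psi(g)=m_h\big(\varphi(h)^*\varphi(hg)\big)\in\lambda(g)\MM .
\]
Then $\|\psi(g)\|\leq1$, $\psi(1)=1$, $\psi(g^{-1})=\psi(g)^*$ and $\nn{\psi(g)-\varphi(g)}\leq\eta$. By invariance of $m$,
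\[
\psi(gg')-\psi(g)\psi(g')=m_h\Big(\big(\varphi(h)^*\varphi(hg)-\psi(g)\big)\big(\varphi(hg)^*\varphi(hgg')-\psi(g')\big)\Big).
\]
So $\psi$ has defect at most $4\eta^2$. In particular $\nn{1-\psi(g)^*\psi(g)}\leq4\eta^2$, and $\varphi'(g)=\psi(g)|\psi(g)|^{-1}\in\UU$ is within $4\eta^2$ of $\psi(g)$. The section $\varphi'$ has defect at most $16\eta^2$ and is within $\eta+4\eta^2$ of $\varphi$. Iterating this construction from $\Pi|_L$, we obtain a sequence which converges uniformly to a lift within $2\ep$ of $\Pi|_L$.

(ii) The contraction $y=m_h(\varphi_1(h)^*\varphi_2(h))\in\MM$ satisfies $\varphi_1(g)y=y\varphi_2(g)$ and $\nn{y-1}\leq\delta$. Hence $\nn{1-y^*y}\leq2\delta$, and we can take $v=y|y|^{-1}$.
\end{proof}

The mean pays no attention to the topology of $L$. Continuity is recovered by an argument of the kind used by Shtern \cite{Sht}.

\begin{lemma}\label{lem:cont}
A lift $\varphi$ of a subgroup $L<G$ with $\sup_{g\in L}\|\varphi(g)-\Pi(g)\|\leq\delta<1$ is continuous.
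\end{lemma}

\begin{proof}
Let $S$ be the intersection of the weak closures of the sets $\varphi(V)$, where $V$ runs over the neighborhoods of $1$ in $L$. It consists of contractions and is closed under adjoints. It is also closed under products, because multiplication is separately weakly continuous. Since $\Pi(g)\to1$, every $T\in S$ satisfies $\|T-1\|\leq\delta$. Applying this to the powers of $T^*T$ shows that $T^*T=1$, so the invertible operator $T$ is unitary. Applying it to the powers of $T$ shows that $T=1$. By weak compactness, $\varphi(g)\to1$ weakly as $g\to1$, and hence strongly.
\end{proof}

We say that $a\in G$ \emph{contracts} $u\in G$ if $a^kua^{-k}\to1$ as $k\to\infty$. The next lemma is where the trace enters. Its second part is Mautner's lemma.

\begin{lemma}\label{lem:contract}
Let $\varphi$ be a continuous lift of $L<G$, and suppose that $a\in L$ contracts $u\in L$.
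\begin{enumerate}[(i)]
\item If $\varphi'$ is a continuous lift of $L$ with $\varphi'(a)=\varphi(a)$, then $\varphi'(u)=\varphi(u)$.
\item If $x\in\MM$ and $\varphi(a)x\varphi(a)^*\in\C x$, then $x$ commutes with $\varphi(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_k=a^kua^{-k}$. The unitaries $w_k=\varphi(u_k)^*\varphi'(u_k)$ lie in $\MM$, are conjugate to each other by powers of $\varphi(a)$, and tend strongly to $1$. Hence $\tau(w_0)=\lim\tau(w_k)=1$, so $w_0=1$. This proves (i). In (ii), the number $\|\varphi(u_k)x\varphi(u_k)^*-x\|_2$ is independent of $k$ and tends to $0$.
\end{proof}

\section{Root groups and central extensions}

Choose a maximal $k_i$-split torus in each $\mathbf G_i$. Let $A<G$ be the product of the groups of rational points of these tori, and let $N$ be the corresponding product for their normalizers. Let $\Phi$ be the disjoint union of the sets of indivisible relative roots. For $\alpha\in\Phi$ let $U_\alpha<G$ be the root group, which includes the contribution of $2\alpha$ when that is a root. For a positive system in $\Phi$, let $U$ be the group generated by the positive root groups. We need the following standard facts, see \cite{BT}, \cite[\S6.1]{BrT} and \cite[Ch.~I]{Mar}.
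\begin{enumerate}[(R1)]
\item The group $AU$ is solvable. The group $N$ normalizes $A$, acts on $\Phi$ as the Weyl group, and $nU_\alpha n^{-1}=U_{n\alpha}$. An element $a\in A$ contracts all of $U_\alpha$ if $|\alpha(a)|<1$, and centralizes $U_\alpha$ if $\alpha(a)=1$.
\item For $1\neq u\in U_\alpha$ there are $v,v'\in U_{-\alpha}$ such that $vuv'$ belongs to $N$ and induces the reflection in $\alpha$.
\item $N\cap U=\{1\}$. If $\alpha$ is simple, then $U=U'U_\alpha$, where $U'$ is generated by the other positive root groups. The reflection in $\alpha$ permutes these other root groups.
\item The root groups generate $G$, and $G=\Omega A\Omega$ for some compact set $\Omega$.
\end{enumerate}
For $\beta\in\Phi$, choose $m\in U_{-\beta}U_\beta U_{-\beta}$ as in (R2), and consider the subgroups
\[
A_\beta=\{a\in A:\beta(a)=1\},\qquad A^\beta=\{[a,m]:a\in A\}
\]
of $A$. Each element of $A^\beta$ is a product of six elements of $U_\beta\cup U_{-\beta}$, and
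\begin{equation}\label{eq:coroot}
|\alpha([a,m])|=|\beta(a)|^{\langle\alpha,\beta^\vee\rangle}\qquad(\alpha\in\Phi).
\end{equation}

\begin{lemma}\label{lem:bg}
There are roots $\beta_1,\dots,\beta_p$ such that $G=U_{\beta_1}\cdots U_{\beta_p}$.
\end{lemma}

\begin{proof}
Let $Y_j$ be the set of products of $j$ elements of root groups. It suffices to show that $G=Y_j$ for some $j$. These sets are $\sigma$-compact and cover $G$. By Baire's theorem one of them has an interior point, so each compact subset of $G$ lies in some $Y_j$. The homomorphism $a\mapsto(\log|\alpha(a)|)_{\alpha\ \mathrm{simple}}$ is proper on $A$. By \eqref{eq:coroot} and the invertibility of the Cartan matrix, the product of the groups $A^\beta$ over the simple roots is cocompact in $A$. Hence $A$ lies in some $Y_j$, and (R4) completes the proof.
\end{proof}

Use Lemma~\ref{lem:amen}(i) to fix a lift $\sigma$ of $A$ within $2\ep$ of $\Pi$. For each positive system, the same lemma gives a lift of $AU$ within $2\ep$ of $\Pi$. By Lemma~\ref{lem:amen}(ii) we can conjugate it by a unitary within $12\ep$ of $1$ so that it extends $\sigma$. It is then within $26\ep$ of $\Pi$, and so it is continuous by Lemma~\ref{lem:cont}. If $\alpha$ belongs to two positive systems, the two lifts agree on $AU_\alpha$ by Lemma~\ref{lem:contract}(i). We can therefore denote all of them by $\sigma$. If $u_1,\dots,u_j$ are elements of root groups, then by \eqref{eq:Pi}
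\begin{equation}\label{eq:words}
\nn{\sigma(u_1)\cdots\sigma(u_j)-\Pi(u_1\cdots u_j)}\leq27j\ep .
\end{equation}

Let $\CC$ be the von Neumann algebra of those elements of $\MM$ which commute with $\sigma(U_\beta)$ for all $\beta\in\Phi$, and let $\ZZ$ be its center. The rank assumption is used only in the following proposition.

\begin{proposition}\label{prop:comm}
For every $\alpha\in\Phi$ we have $\MM\cap\sigma(A_\alpha)'=\MM\cap\sigma(A)'=\CC$.
\end{proposition}

\begin{proof}
We begin with an observation. Let $B<A$, and let $\mathcal V\subset\MM$ be a subspace normalized by $\sigma(B)$. Suppose that each $b\in B$ is a product of at most $\max(p,6)$ elements $u$ of root groups for which $\sigma(u)$ commutes with $\mathcal V$. Then $\sigma(B)$ commutes with $\mathcal V$.

Indeed, by \eqref{eq:words} we can write $\sigma(b)=wy$, where $y$ commutes with $\mathcal V$, $w\in U(\MM)$ and $\|w-1\|=O(\ep)$. So $\|\sigma(b)x\sigma(b)^*-x\|_2\leq\frac12\|x\|_2$ for all $b\in B$ and $x\in\mathcal V$. A group of unitary operators which lies within distance $\frac12$ of the identity is trivial. This proves the observation.

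Taking $B=A$ and $\mathcal V=\CC$ gives $\CC\subset\MM\cap\sigma(A)'$. It remains to show that $\CC_\alpha=\MM\cap\sigma(A_\alpha)'$ is contained in $\CC$. Note that $\sigma(A)$ normalizes $\CC_\alpha$.

In case (A), the closed subgroup $A_\alpha$ is noncompact, since $G$ has rank at least two. As $\G$ is irreducible, $A_\alpha$ acts ergodically on $X$, see \cite{HM} and \cite[Ch.~II, \S7]{Mar}. For $x,x'\in\CC_\alpha$ the function $\Tr(x(\cdot)^*x'(\cdot))$ is $A_\alpha$-invariant and hence constant. An orthonormal family in $\CC_\alpha$ is thus orthonormal at almost every point, and $\dim\CC_\alpha\leq n^2$. It follows that $\CC_\alpha$ is spanned by joint eigenvectors of the abelian group $\sigma(A)$. These belong to $\CC$ by Lemma~\ref{lem:contract}(ii).

In case (B), let $\beta$ be a root which is not proportional to $\alpha$. Some element of $A_\alpha$ contracts $U_\beta$, so $\CC_\alpha$ commutes with $\sigma(U_\beta)$ by Lemma~\ref{lem:contract}(ii). Only the roots $\pm\alpha$ are left. The irreducible component of $\Phi$ which contains $\alpha$ has rank at least two, so it contains a root $\beta$ that is neither proportional nor orthogonal to $\alpha$. The observation, with $B=A^\beta$, shows that $\CC_\alpha$ commutes with $\sigma(A^\beta)$. By \eqref{eq:coroot}, each of $U_\alpha$ and $U_{-\alpha}$ is contracted by an element of $A^\beta$. Another application of Lemma~\ref{lem:contract}(ii) gives $\CC_\alpha\subset\CC$.
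\end{proof}

\begin{proposition}\label{prop:central}
If $u_1,\dots,u_j$ are elements of root groups with $u_1\cdots u_j=1$, then $\sigma(u_1)\cdots\sigma(u_j)\in\ZZ$.
\end{proposition}

\begin{proof}
Let $\NN$ be the group of all $y\in\UU$ such that $n=q(y)$ belongs to $N$ and
\[
y\sigma(a)y^*=\sigma(nan^{-1})\qquad\text{for all }a\in A .
\]
By Proposition~\ref{prop:comm}, the kernel of $q:\NN\to N$ is $U(\CC)$. This map is onto. Indeed, for $n\in N$ the lift $a\mapsto\Pi(n)\sigma(n^{-1}an)\Pi(n)^*$ of $A$ is within $6\ep$ of $\sigma$. By Lemma~\ref{lem:amen}(ii), $v\Pi(n)\in\NN$ for some $v\in U(\MM)$.

Let $y\in\NN$ and $n=q(y)$. Then $g\mapsto y\sigma(n^{-1}gn)y^*$ is a continuous lift of $AU_{n\alpha}$ which agrees with $\sigma$ on $A$. Lemma~\ref{lem:contract}(i) yields
\begin{equation}\label{eq:rel1}
y\sigma(u)y^*=\sigma(nun^{-1})\qquad(u\in U_\alpha,\ \alpha\in\Phi).
\end{equation}
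Next let $1\neq u\in U_\alpha$, take $v,v'$ as in (R2), and choose $y\in\NN$ with $q(y)=vuv'$. Since $A_\alpha$ centralizes $v$, $u$ and $v'$, the element $y^*\sigma(v)\sigma(u)\sigma(v')$ of $\MM$ commutes with $\sigma(A_\alpha)$. By Proposition~\ref{prop:comm} it lies in $U(\CC)\subset\NN$. Therefore
\begin{equation}\label{eq:rel2}
\sigma(U_\alpha)\subset\sigma(U_{-\alpha})\,\NN\,\sigma(U_{-\alpha}).
\end{equation}

Fix a positive system. We claim that $\GG=\sigma(U)\,\NN\,\sigma(U)$ is a group. This set is closed under inverses and under left multiplication by $\sigma(U)$. By \eqref{eq:rel1} it is closed under left multiplication by those elements of $\NN$ which act trivially on $\Phi$. So it is enough to prove that $y\sigma(u)y'\in\GG$ whenever $u\in U$, $y,y'\in\NN$, and $y$ induces the reflection in a simple root $\alpha$.

By (R3) and \eqref{eq:rel1} we may assume that $u\in U_\alpha$. Let $n'=q(y')$. If $n'^{-1}\alpha$ is positive, then $y\sigma(u)y'=yy'\sigma(n'^{-1}un')\in\GG$. Otherwise $n'^{-1}U_{-\alpha}n'\subset U$, and by \eqref{eq:rel2} and \eqref{eq:rel1}
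\[
y\sigma(u)y'\in y\,\sigma(U_{-\alpha})\,\NN\,\sigma(U_{-\alpha})\,y'\subset\sigma(U_\alpha)\,\NN\,\sigma(U).
\]
This proves the claim.

By \eqref{eq:rel1}, $\GG$ contains $\sigma(U_\beta)$ for every $\beta\in\Phi$. So $w=\sigma(u_1)\cdots\sigma(u_j)$ has the form $\sigma(u)y\sigma(u')$ with $u,u'\in U$ and $y\in\NN$. Since $q(w)=1$ and $N\cap U=\{1\}$, we get $q(y)=1$ and $u'=u^{-1}$. Thus $y\in\CC$ and $w=y$. On the other hand, $w$ commutes with $\CC$ because each $\sigma(u_i)$ does.
\end{proof}

What remains is an abelian problem. Its solution is well known, and we record it in the form we need. For $b:G\to\R$, write $db(g,h)=b(g)+b(h)-b(gh)$.

\begin{lemma}\label{lem:cocycle}
Every bounded Borel $2$-cocycle $\omega:G\times G\to\R$ can be written uniquely as $\omega=t\cdot c+db$, with $t\in\R^r$ and $b$ a bounded Borel function. Moreover $|t|+\sup|b|\leq C_1\sup|\omega|$, where $C_1$ depends only on $G$ and $s$.
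\end{lemma}

\begin{proof}
The Borel cohomology of $G$ with real coefficients agrees with its continuous cohomology \cite{AM}, to which the non-archimedean factors do not contribute \cite[Ch.~X, XII]{BW}. For the archimedean part, the second cohomology is the space of real valued homomorphisms on the fundamental group \cite[\S7]{BIW}. So the coordinates of $c$ represent a basis, and $\omega=t\cdot c+db$ for a unique $t$ and some Borel function $b$.

As $db$ is bounded, $b$ is at bounded distance from a homogeneous quasimorphism $\bar b$. The restriction of $\bar b$ to the solvable group $AU_\alpha$ is a homomorphism, so it vanishes on $U_\alpha=[A,U_\alpha]$. By Lemma~\ref{lem:bg}, $\bar b$ is bounded, and hence so is $b$. It is unique because bounded homomorphisms to $\R$ vanish. Thus $(t,b)\mapsto t\cdot c+db$ is a bounded linear bijection between Banach spaces, and the estimate follows from the open mapping theorem.
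\end{proof}

\vskip 8pt
\centerline{\emph{Proof of Theorem~\ref{thm:main}}}
\begin{proof}
We first construct a homomorphism $\tG\to\UU$. The product map $U_{\beta_1}\times\dots\times U_{\beta_p}\to G$ is a continuous surjection from a $\sigma$-compact metrizable space, so it has a Borel section $g\mapsto(u_1(g),\dots,u_p(g))$. Put
\[
\theta(g)=\sigma(u_1(g))\cdots\sigma(u_p(g)).
\]
Then $\theta$ is a Borel section of $q$, its values commute with $\ZZ$, and it is within $27p\ep$ of $\Pi$. By Proposition~\ref{prop:central}, $\theta(g)\theta(h)\theta(gh)^*$ is a unitary of $\ZZ$. It is within $O(\ep)$ of $1$, so by taking its logarithm we can write
\[
\theta(g)\theta(h)=\exp(2\pi i\,\omega(g,h))\,\theta(gh),\qquad\omega(g,h)\in\ZZ_{sa},\quad\nn{\omega(g,h)}=O(\ep).
\]
Because $\ZZ$ is commutative and $\omega$ is small, associativity implies that $\omega$ is an additive $2$-cocycle.

Let $E$ be the space of self-adjoint normal functionals on $\ZZ$, with the norm dual to $\nn{\cdot}$. Then $\ZZ_{sa}=E^*$ isometrically. In case (B) this is the usual duality, and in case (A) we have seen that $\ZZ$ is finite dimensional. For $\xi\in E$, apply Lemma~\ref{lem:cocycle} to the Borel cocycle $\xi\circ\omega$. The resulting numbers $t_j$ and $b(g)$ are bounded linear functions of $\xi$. They define elements $T_j$ and $B(g)$ of $\ZZ_{sa}$, of norm $O(\ep)$, such that $B$ is Borel and $\omega=c\cdot T+dB$. Hence
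\[
\Theta(z^ks(g))=\exp\big(2\pi i\,(k\cdot T-B(g))\big)\,\theta(g)
\]
is a Borel homomorphism $\tG\to\UU$ over the covering map, and
\begin{equation}\label{eq:Theta}
\nn{\Theta(z^ks(g))-\Pi(g)}\leq(1+|k|)\,O(\ep).
\end{equation}

Now we return to the lattice, by Mackey's argument for cocycles on the transitive space $X=\tG/\tGa$. Below, $\tilde g$ denotes an element of $\tG$ with image $g\in G$. Choose a Borel function $f:\tG\times X\to U(M)$ such that $\Theta(\tilde g)=\lambda(g)f(\tilde g,\cdot)$ for almost every $\tilde g$. Put
\[
K(\tilde g,\tilde h)=f(\tilde g\tilde h^{-1},h\G).
\]
Since $\Theta$ is a homomorphism, $K(\tilde g,\tilde h)K(\tilde h,\tilde l)=K(\tilde g,\tilde l)$ for almost all triples. By Fubini's theorem we can fix $\tilde l$ so that $F=K(\cdot,\tilde l)$ satisfies
\begin{equation}\label{eq:KF}
K(\tilde g,\tilde h)=F(\tilde g)F(\tilde h)^*\qquad\text{almost everywhere.}
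\end{equation}
For $\tilde\gamma\in\tGa$ we have $K(\tilde g\tilde\gamma,\tilde h\tilde\gamma)=K(\tilde g,\tilde h)$. So $F(\tilde g)^*F(\tilde g\tilde\gamma)$ is almost everywhere equal to a constant $\rho(\tilde\gamma)$, and $\rho:\tGa\to U(M)$ is a homomorphism.

It remains to verify \eqref{eq:main}. Write $\approx$ for equality up to $O(\ep)$ in the norm $\nn{\cdot}$. Statements that hold almost everywhere on $\tG$ may be restricted to $s(G)$, since the kernel of \eqref{eq:ext} is discrete. We have $s(g)s(h)^{-1}=z^{-c(gh^{-1},h)}s(gh^{-1})$, and $c$ is bounded. So \eqref{eq:Theta} and \eqref{eq:KF} give, for $\zeta\in\{1,z_1,\dots,z_r\}$ and almost all $g,h\in G$,
\[
F(\zeta s(g))F(s(h))^*\approx\pi\big(\ell(g)\ell(h)^{-1}\big)\approx\pi(\ell(g))\pi(\ell(h))^* .
\]
Fix $h$ for which this holds for almost all $g$. Multiply $F$ on the right by the constant unitary $F(s(h))^*\pi(\ell(h))$. This preserves \eqref{eq:KF} and replaces $\rho$ by a conjugate. Afterwards
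\[
F(\zeta s(g))\approx\pi(\ell(g))\qquad\text{for almost all }g .
\]
It follows that $\rho(z_j)=F(s(g))^*F(z_js(g))\approx1$. Finally, for $\gamma\in\G$ and almost all $g$,
\[
\rho(s(\gamma))=F(s(g))^*F(s(g\gamma))\,\rho(z^{c(g,\gamma)})\approx\pi(\ell(g))^*\pi(\ell(g)\gamma)\approx\pi(\gamma).\qedhere
\]
\end{proof}

\section{Winding numbers and stability}

In this section $\G$ is an irreducible lattice and $G$ has rank at least two. If $\pi$ takes values in a von Neumann algebra with a finite trace $\tau$, we define $\wn_\tau(\pi,x)\in\R$ by \eqref{eq:wn}, with $\tau$ in place of $\Tr$. For an $\ep$-representation, the product of commutators in \eqref{eq:wn} is within $6d\ep$ of $1$.

\begin{lemma}[cf.\ Lemma 5, \cite{Kaz}]\label{lem:wn}
Let $x\in H_2(\G,\Z)$ be given by a relation $\prod_{i=1}^d[a_i,b_i]=1$. Let $\pi$ and $\pi'$ be $\ep$-representations in the same algebra, with $\ep<1/(30d)$. If they differ by less than $1/(5d)$ at each $a_i$ and $b_i$, then $\wn_\tau(\pi,x)=\wn_\tau(\pi',x)$.
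\end{lemma}

\begin{proof}
Join $\pi(a_i)$ to $\pi'(a_i)$, and $\pi(b_i)$ to $\pi'(b_i)$, by the exponential paths $u_i(t)$ and $v_i(t)$. Then $w(t)=\prod_i[u_i(t),v_i(t)]$ satisfies $\|w(t)-1\|<1$, and the derivative of $\tau(\log w(t))$ is $\tau(w'(t)w(t)^*)$. This expression is additive under pointwise products of paths, so it vanishes on a product of commutators.
\end{proof}

The pairing of the extension class with $x$ is the vector $\langle c,x\rangle\in\Z^r$ determined by $\prod_i[s(a_i),s(b_i)]=z^{\langle c,x\rangle}$.

\begin{proposition}\label{prop:wn}
\begin{enumerate}[(i)]
\item Let $\pi$ and $\rho$ be as in Theorem~\ref{thm:main}, and set $t_j=\frac1{2\pi i}\log\rho(z_j)$. If $\ep$ is small enough in terms of the relation that gives $x$, then
\begin{equation}\label{eq:formula}
\wn_\tau(\pi,x)=\sum_{j=1}^r\tau(t_j)\,\langle c,x\rangle_j .
\end{equation}
\item There are $x_1,\dots,x_r\in H_2(\G,\Z)$ such that the vectors $\langle c,x_i\rangle$ span $\R^r$.
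\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma~\ref{lem:wn} we may replace $\pi$ by $\rho\circ s$. The product of commutators then becomes $\rho(z^{\langle c,x\rangle})=\exp(2\pi i\sum_j\langle c,x\rangle_jt_j)$, and the exponent is small.

(ii) Suppose that $t\in\R^r$ is orthogonal to all the vectors $\langle c,x\rangle$. Then $t\cdot c$ is trivial in $H^2(\G,\R)$. The restriction $H^2_{cb}(G,\R)\to H^2_b(\G,\R)$ in bounded cohomology is injective for every lattice \cite[\S8.6]{Mon}. The comparison map $H^2_b(\G,\R)\to H^2(\G,\R)$ is injective for irreducible lattices of higher rank \cite{BM}. So $t\cdot c$ is trivial on $G$, and $t=0$ by Lemma~\ref{lem:cocycle}.
\end{proof}

Suppose in particular that $\rho$ is a representation of $\tGa$ with $\rho(z^k)=\exp(2\pi i\,t\cdot k)1$, where $t\in\R^r$ is small. Then $\rho\circ s$ is an $O(|t|)$-representation of $\G$, and
\begin{equation}\label{eq:scalar}
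\wn_\tau(\rho\circ s,x_i)=\tau(1)\;t\cdot\langle c,x_i\rangle .
\end{equation}
One of these numbers is nonzero unless $t=0$. Combining this with Theorem~\ref{thm:main}, we see that every finite dimensional $\ep$-representation with $\ep$ small is within $C\ep$ of the direct sum of a genuine representation and of projective representations, each of which has a nonzero winding number.

\begin{theorem}\label{thm:stab}
For an irreducible lattice $\G$ in a group $G$ of rank at least two, the following conditions are equivalent.
\begin{enumerate}[(i)]
\item There are $\ep_1,C>0$ such that, for all $n$ and all unitarily invariant submultiplicative norms on $M_n(\C)$, every $\ep$-representation $\G\to U(n)$ with $\ep\leq\ep_1$ is uniformly within $C\ep$ of a representation.
\item $\G$ is Ulam stable.
\item For each $x\in H_2(\G,\Z)$ there is $\ep>0$ such that $\wn(\pi,x)=0$ for all finite dimensional $\ep$-representations $\pi$.
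\item There is $m\geq1$ such that $z_1^m,\dots,z_r^m$ are trivial in every finite quotient of $\tGa$.
\end{enumerate}
\end{theorem}

\begin{proof}
It is clear that (i) implies (ii), and (ii) implies (iii) by Lemma~\ref{lem:wn}.

Assume (iii). Let $Y\subset\R^r/\Z^r$ be the set of characters of $\Z^r$ which occur in finite dimensional unitary representations of $\tGa$. Taking tensor products and conjugates shows that $Y$ is a subgroup. Since $\Z^r$ is central, each element of $Y$ occurs in a representation on which $\Z^r$ acts by scalars. By \eqref{eq:scalar} and condition (iii) for $x_1,\dots,x_r$, the point $0$ is isolated in $Y$. So $Y$ is finite, say of order $m$. The elements $z_j^m$ then act trivially in every finite dimensional unitary representation, and (iv) follows.

Assume (iv), and let $\rho$ be given by Theorem~\ref{thm:main}. Irreducible lattices of higher rank are finitely generated, see \cite[Ch.~IX]{Mar} and \cite{Rag}. Hence $\rho(\tGa)$ is a finitely generated linear group, and it is residually finite by Malcev's theorem. Therefore $\rho(z_j)^m=1$. Since $\|\rho(z_j)-1\|\leq C\ep$, we get $\rho(z_j)=1$ as soon as $C\ep<1/m$. Then $\rho\circ s$ is a representation of $\G$, which proves (i).
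\end{proof}

\begin{corollary}\label{cor:stable}
An irreducible lattice $\G$ in a group $G$ of rank at least two is Ulam stable, with a linear estimate, in each of the following cases:
\begin{enumerate}[(a)]
\item $G$ has no real factor of Hermitian type;
\item all the fields $k_i$ are archimedean and $\G$ has finite congruence kernel;
\item all the fields $k_i$ are archimedean and $G/\G$ is not compact.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), condition (iv) is vacuous. In the other two cases $\G$ is arithmetic \cite{Mar}. Deligne's theorem \cite{Del}, in the generality of \cite[\S2]{BLSW}, states that a finite congruence kernel implies (iv). For non-uniform lattices the congruence kernel is finite by work of Serre and Raghunathan, see \cite{PR}.
\end{proof}

\begin{remark}
Ulam stability passes to quotients, because a representation which is uniformly close to $1$ on a subgroup is trivial on that subgroup. So Corollary~\ref{cor:stable} also applies to irreducible lattices in all connected linear semisimple Lie groups of higher rank without compact factors. Serre's conjecture predicts that the congruence kernel of such a lattice is always finite. A single one that fails to be Ulam stable would therefore disprove the conjecture.
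\end{remark}

With von Neumann algebras as targets, no arithmetic condition appears.

\begin{corollary}\label{cor:vn}
Let $\G$ be an irreducible lattice in $G$, and suppose that every factor $G_i$ has rank at least two. Then $\G$ is Ulam stable in the operator norm with respect to all von Neumann algebras with a faithful normal tracial state if and only if $G$ has no real factor of Hermitian type.
\end{corollary}

\begin{proof}
If $r=0$, apply Theorem~\ref{thm:main}. If $r>0$, take a small $t\neq0$ and consider the regular projective representation of $\G$ with multiplier $\exp(2\pi i\,t\cdot c)$. It is an $O(|t|)$-representation with values in the twisted group von Neumann algebra, which has a faithful normal tracial state. By \eqref{eq:scalar} and Lemma~\ref{lem:wn}, its distance from the representations of $\G$ in that algebra is bounded below as $t\to0$.
\end{proof}

\begin{example}
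Let $\G=Sp_{2g}(\Z)$ with $g\geq2$, so that $r=1$. The class $x_1$ of Proposition~\ref{prop:wn} has infinite order. By \cite{Dad}, there are maps $\pi:\G\to U(n)$ with $\wn(\pi,x_1)\neq0$ which are as multiplicative as we wish on any prescribed finite set. By Corollary~\ref{cor:stable}, their defect cannot be made uniformly small. By the proof of Corollary~\ref{cor:vn}, a nonzero winding number does become compatible with a uniformly small defect once matrices are replaced by a finite von Neumann algebra.
\end{example}

\end{document}
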